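\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\pma}{p_{\max}}
\newcommand{\hP}{\widehat\Pi}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SDP}{SDP}

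\title{Strong convergence of sparse inhomogeneous Erd\H{o}s--R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study inhomogeneous Erd\H{o}s--R\'enyi graphs of fixed mean degree $d$, and the symmetric matrices computed from such a graph by a local rule once its vertices of large degree have been isolated. For every rule we find the limit of the entire spectrum. It consists of the eigenvalues that the rule produces on finite trees, and of deterministic outliers attached to the eigenvalues $\mu$ of the expectation matrix with $\mu^2>d$. This is the counterpart, for graphs whose local limit is a random tree, of the theorems of Friedman and of Bordenave and Collins. For stochastic block models we also obtain the multiplicities and eigenvectors of the outliers.

We deduce that the semidefinite relaxation of minimum bisection has a limiting value on $G(n,d/n)$, and that local algorithms attain it. For every $d>1$, we prove that this value fails to detect two communities on an interval strictly above the Kesten--Stigum threshold, as predicted by statistical physics. The proof of strong convergence involves no counting of long walks: it rests on the removal of a single edge.
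\end{abstract}

\section{Introduction}

This paper determines which eigenvalues of a random graph of bounded mean degree are not explained by its local geometry. Benaych-Georges, Bordenave and Knowles \cite{BBK} distinguish three sources of extreme eigenvalues of an inhomogeneous Erd\H{o}s--R\'enyi graph: the bulk, exceptional vertices, and the expectation matrix. For spectral clustering, one needs to know whether this list is complete and exactly when the third source is visible.

For the adjacency matrix, the largest degrees hide the expectation matrix as soon as the mean degree satisfies $d\ll\sqrt{\log n/\log\log n}$ \cite{KS,BBK}. The eigenvalues that they create have since been described in great detail \cite{ADK1,TY,ADK2,ADK3,HM,BK}. At bounded $d$ one must therefore use another matrix. Removing the vertices of large degree restores a bound $O(\sqrt d)$ on the centred adjacency matrix \cite{FO,CO,LLV}, but such bounds locate neither the edge of the spectrum nor the outliers. Sharp results are known for special matrices tied to non-backtracking or self-avoiding walks \cite{Mas,BLM}, most recently for the Bethe Hessian \cite{DM1,DM2}.

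Much more is known for random regular graphs and random lifts. Friedman's theorem \cite{Fri} was extended by Bordenave and Collins \cite{BC} to all polynomials in random permutations, a property called \emph{strong convergence}; see also \cite{HY,CGTV}. In those models the local limit is a periodic tree, and the outliers lie in an explicit invariant subspace. Neither holds for Erd\H{o}s--R\'enyi graphs, and to our knowledge no such theorem was available for them.

We prove one here. Let $H_G$ be any symmetric matrix whose entries are computed from bounded neighbourhoods in the trimmed graph, and let $P$ be the matrix of edge probabilities. Informally,
\begin{equation}\label{informal}
\spec(H_G)\;\approx\;\bigcup_{T\text{ finite tree}}\spec(H_T)\;\;\cup\bigcup_{\mu\in\spec(P),\ \mu^2>d}\spec(H_\mu)\,,
\end{equation}
where $H_\mu$ is a deterministic operator built from the Galton--Watson tree. The rank of $P$ need not be bounded.

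Since \eqref{informal} holds for all local matrices, one can optimize over them. This gives access to semidefinite programming, the other standard remedy for large degrees. Montanari and Sen \cite{MS} showed that the value of the basic relaxation detects two communities down to the Kesten--Stigum threshold in the limit $d\to\infty$. Two questions remained at fixed $d$. Fan and Montanari \cite{FM} asked how well local algorithms solve the relaxation, and obtained a fraction at least $8/9$ of the optimum. Javanmard, Montanari and Ricci-Tersenghi \cite{JMR} predicted, from a nonrigorous cavity computation, that semidefinite programming misses the threshold. We show that local algorithms with a shared random seed are asymptotically optimal, and that the test of \cite{MS} misses the threshold for every $d>1$.

The proof of \eqref{informal} has two steps. First, we write the mass of an outlying eigenvector as a sum over edges, each term pairing the two sides of its edge. Second, we remove the edge. The eigenvector is flat, so it responds to this change as it would on a tree. The two endpoints are now independent, and the sum becomes a bilinear form in $P$. Hence every outlier must correlate with $P$, and a law of large numbers locates it. Resampling edges is also central to the work of Huang and Yau \cite{HY} on regular graphs.

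Below we state our results. Section \ref{sec:spec} proves those on the spectrum, and Section \ref{sec:sdp} those on semidefinite programming. The latter need an estimate for weighted paths in a Galton--Watson tree, which is the subject of Section \ref{sec:growth}.

\paragraph{Notation.} We write $|\cdot|$ for the norm of a vector, $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The coordinate vectors are $\one_x$, the adjacency matrix is $A$, and $D_x$ is the degree of $x$. Balls are induced subgraphs. An event holds w.h.p.\ if its probability tends to $1$ as $n\to\infty$.

\subsection{Hypotheses and definitions}

Let $P=(p_{ij})$ be a symmetric $n\times n$ matrix with nonnegative entries. The graph $G$ contains each edge $\{i,j\}$, $i\neq j$, independently with probability $p_{ij}$. We fix $d,\kappa>0$ and assume that
\begin{equation}\label{hyp}
\sum_jp_{ij}=d\quad\text{for all }i\,,\qquad \pma:=\max_{i,j}p_{ij}\le n^{-1/2-\kappa}\,.
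\end{equation}
The exponent $1/2$ marks the point at which bounded connected subgraphs with two cycles can start to appear.

Given an integer $\Delta$, the \emph{trimmed graph} $G^\circ$ is obtained by marking each vertex $x$ with $\min(D_x,\Delta+1)$ and erasing all edges at vertices of degree larger than $\Delta$. Its adjacency matrix, degrees and marked balls are $A^\circ$, $D^\circ_x$ and $B^\circ_r(x)$.

\begin{definition}
A \emph{rule} $a$ of order $\Delta$ and range $R\ge1$ assigns a real matrix $a_T$ to every locally finite tree $T$. The entry $a_T(x,y)$ vanishes unless $y\in B^\circ_R(x)$, and depends only on the isomorphism class of $(B^\circ_R(x),x,y)$. For a finite graph $G$ with universal cover $\tilde G$, we set
\[
a_G(x,y):=\sum_{\tilde y\text{ above }y}a_{\tilde G}(\tilde x,\tilde y)\,,
\]
where $\tilde x$ is any vertex above $x$. For a symmetric rule $H$, we denote by $\Sigma=\Sigma(H)$ the closure of the union of the sets $\spec(H_T)$ over all finite trees $T$.
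\end{definition}

The cover only serves to define the entries near short cycles. Rules of all orders and ranges form a $*$-algebra, and $a\mapsto a_G$ is a $*$-homomorphism. The rows and columns of $a_G$ have boundedly many nonzero entries, all bounded, so that $\sup_G\|a_G\|<\infty$. The basic example is $H=A^\circ$ with $\Delta\ge2$, for which $\Sigma=[-2\sqrt{\Delta-1},2\sqrt{\Delta-1}]$.

Let $(\T,o)$ be the Galton--Watson tree with Poisson$(d)$ offspring. For $\mu\in[-d,d]$, give its vertices signs such that $\sigma_o$ is uniform and the products $\sigma_x\sigma_y$ along edges are independent with mean $\mu/d$. This marked tree satisfies the mass transport principle \cite{AL}: $\E\sum_yF(o,y)=\E\sum_yF(y,o)$ for every isomorphism-invariant $F\ge0$.

\begin{definition}
For a rule $a$, set $[a]:=\sum_ya_\T(o,y)\sigma_y$. Let $\cH_\mu$ be the closure of these random variables in $L^2$. A rule $H$ acts on $\cH_\mu$ by
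\[
(H_\mu\phi)(\T,\sigma,o):=\sum_yH_\T(o,y)\,\phi(\T,\sigma,y)\,.
\]
\end{definition}

Thus $H_\mu[a]=[Ha]$. By mass transport, $H_\mu$ is bounded, it is self-adjoint if $H$ is symmetric, and
\begin{equation}\label{tau}
\langle[a],[b]\rangle=\tau_\mu(a^*b)\,,\qquad \tau_\mu(b):=\E\sum_yb_\T(o,y)\,(\mu/d)^{\dist(o,y)}\,.
\end{equation}
Note that $\tau_\mu(b)$ is a polynomial in $\mu$.

\subsection{Relation between the spectrum, finite trees and the expectation matrix}

The assumption on $\spec(P)$ in our main theorem always holds along a subsequence.

\begin{theorem}\label{th:main}
Assume \eqref{hyp}, and that $\spec(P)$ converges in Hausdorff distance to a compact set $\mathcal M$. For every symmetric rule $H$, the set $\spec(H_G)$ converges in probability, in Hausdorff distance, to
\[
\mathcal S:=\Sigma\;\cup\;\overline{\bigcup_{\mu\in\mathcal M}\spec(H_\mu)}\,.
\]
In particular, $\|a_G\|\to\max\{\sup_T\|a_T\|,\ \sup_{\mu\in\mathcal M}\|a_\mu\|\}$ in probability for every rule $a$.
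\end{theorem}

Remark \ref{rem:unequal} gives an inclusion for unequal mean degrees. The eigenvalues of $P$ that can create outliers are exactly those above the Kesten--Stigum threshold.

\begin{proposition}\label{prop:KS}
If $\mu^2\le d$, then $\spec(H_\mu)\subset\Sigma(H)$ for every symmetric rule $H$. If $\mu^2>d$, this inclusion fails for some $H$.
\end{proposition}

\subsection{Applications to stochastic block models}

Suppose now that $P=\sum_{l=1}^{k}\mu_l\psi_l\psi_l^*$, where the $\psi_l$ are orthonormal and neither $k$ nor the $\mu_l\ne0$ depend on $n$. Let $\overline H:=\bigoplus_lH_{\mu_l}$ act on $\cH:=\bigoplus_l\cH_{\mu_l}$. A tuple of rules $\ba=(a_1,\dots,a_k)$ defines both $[\ba]\in\cH$ and $\ba_G:=\sum_l(a_l)_G\psi_l\in\mathbb R^n$.

\begin{theorem}\label{th:sbm}
Assume \eqref{hyp}. Every $\lambda\in\spec(\overline H)\setminus\Sigma$ is an isolated eigenvalue of $\overline H$, of finite multiplicity $M$. For every small enough $\eta>0$, the spectral projection $\Pi$ of $H_G$ onto $[\lambda-\eta,\lambda+\eta]$ has rank $M$ w.h.p. If $[\ba^1],\dots,[\ba^M]$ lie within $\eps\in(0,1)$ of an orthonormal basis of the eigenspace, then w.h.p.
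\[
\Big\|\Pi-\sum_{i=1}^M\ba^i_G(\ba^i_G)^*\Big\|\le C_M\,\eps\,.
\]
\end{theorem}

The \emph{two-block model} is $p_{ij}=(d+\mu\sigma_i\sigma_j)/n$, where $|\mu|\le d$ and $\sigma\in\{\pm1\}^n$ has sum zero. For $\mu=0$ it is $G(n,d/n)$, and $n$ may then be odd. We obtain the exact threshold for spectral clustering by trimming.

\begin{corollary}\label{cor:trim}
In the two-block model with $\mu>0$, set $\lambda_*:=\lim_j\tau_\mu\big((A^\circ)^{2j}\big)^{1/2j}$. If $\lambda_*>2\sqrt{\Delta-1}$, then w.h.p.\ one of boundedly many extreme eigenvectors of $A^\circ$ has overlap with $\sigma/\sqrt n$ bounded away from zero. Otherwise, for every $\eta>0$, the eigenvectors whose eigenvalues have modulus at least $2\sqrt{\Delta-1}+\eta$ are asymptotically orthogonal to $\sigma/\sqrt n$.
\end{corollary}

\subsection{Consequences for semidefinite programming}

The relaxation of minimum bisection studied in \cite{MS,FM} is
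\[
\SDP(G):=\frac1n\max\Big\{\sum_{i,j}\Big(A_{ij}-\frac dn\Big)X_{ij}\ :\ X\ge0\,,\ X_{ii}=1\text{ for all }i\Big\}\,,
\]
where $X\ge0$ means that $X$ is positive semidefinite. A \emph{local field} $u$ consists of rules $a_1,\dots,a_m$ and diagonal rules $\phi=(\phi_1,\dots,\phi_m)$. It assigns to a vertex $x$ the vector $u_x:=(a_1^*\one_x,\dots,a_m^*\one_x,\phi(x))$. The Gram matrix of these vectors is the covariance of a local algorithm that uses independent Gaussian variables at the vertices and $m$ shared ones. On the tree $\T$ we set
\[
\cE(u):=\E\sum_{y\sim o}\langle u_o,u_y\rangle-d\,|\E\phi(o)|^2\,,\qquad s(d):=\sup\{\cE(u):|u_o|\le1\text{ a.s.}\}\,.
\]

\begin{theorem}\label{th:sdp}
For every $d>1$ there exists $\mu_*(d)>\sqrt d$ such that, in the two-block model with $|\mu|<\mu_*(d)$, we have $\SDP(G)\to s(d)$ in probability.
\end{theorem}

For $\sqrt d<|\mu|<\mu_*(d)$, the two-block model can be distinguished from $G(n,d/n)$ in polynomial time \cite{MNS,Mas,BLM}, yet the relaxation has the same limit in both. Moitra, Perry and Wein \cite{MPW} showed that the recovery threshold moves in a semirandom model, which does not determine $\SDP(G)$ in the block model itself. For random lifts, semidefinite values were derived from strong convergence in \cite{MOSW}.

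\begin{remark}
We do not compute the best $\mu_*(d)$, and Theorem \ref{th:sdp} concerns the optimal value, not the rounding of an optimizer. Theorem \ref{th:main} does not cover untrimmed matrices, nor the complex eigenvalues of nonsymmetric ones. No trimming is imposed in Theorem \ref{th:sdp}.
\end{remark}

\section{Counting the outliers and locating them}\label{sec:spec}

Fix a symmetric rule $H$ of order $\Delta$ and range $R$, and a point $\lambda\notin\Sigma$. We drop the subscript $G$. Set $\gamma:=\dist(\lambda,\Sigma)/2$, and let $\hP$ be the spectral projection of $H$ onto $[\lambda-\gamma,\lambda+\gamma]$. With $\zeta:=(\log n)^{-2}$, define for an interval $I$
\[
I^+:=I+[-\zeta,\zeta]\,,\qquad g_I(t):=\big(1-\dist(t,I)/\zeta\big)_+\,,
\]
and let $\cN(I)$ be the number of eigenvalues of $H$ in $I$. In the first two subsections we only need the row sums of $P$ to be at most $d$.

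\subsection{Removal of one edge}

Let $L:=\lfloor\kappa\log n/(4\log(d+1))\rfloor$. A vertex is \emph{tangled} if its ball of radius $L$ in $G$ has more than one cycle. The expected number of tangled vertices is $o(1)$, by Lemma \ref{lem:tangle}.

\begin{lemma}\label{lem:flat}
There is $c>0$ such that, for large $n$, $|\hP\one_x|\le n^{-c}$ for every untangled $x$.
\end{lemma}

\begin{proof}
Let $q(t):=1-(t-\lambda)^2/K$, with $K$ so large that $q>0$ on the spectrum of $H$ on every graph. Put $q_1:=1-\gamma^2/K$ and $q_2:=1-4\gamma^2/K$, so that $q\le q_2$ on $\Sigma$. If $2kR<L$, the vector $q(H)^k\one_x$ does not change when $G$ is replaced by the ball of radius $L$ around $x$. On this ball $H$ has its spectrum in $\Sigma$, by Lemma \ref{lem:uni}. Hence $q_1^k|\hP\one_x|\le|q(H)^k\one_x|\le q_2^k$.
\end{proof}

Let $e$ be an edge of $G^\circ$. A prime indicates a quantity computed in $G-e$. The trimmed graph of $G-e$ is $G^\circ-e$, with two marks lowered. Therefore $W:=H-H'$ has bounded norm, and its nonzero rows and columns lie in $B^\circ_R(e)$, the ball around the two endpoints.

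\begin{lemma}\label{lem:comp}
Let $0<\delta\le\gamma/2$ and $I^+\subset[\lambda-\delta,\lambda+\delta]$. Set $g:=g_I$ and $\Pi:=1_{I^+}(H)$. Then
\begin{equation}\label{lip}
\|g(H)-g(H')\|_2\le\zeta^{-1}\big(\|W\Pi\|_2+\|W\Pi'\|_2\big)\,.
\end{equation}
Let $b,w$ be vectors of norm $O(1)$, supported on boundedly many untangled vertices, with $|(H-\lambda)w-b|=O(\delta)$. Then
\begin{equation}\label{comp}
\big|g(H)b-g(H')(b-Ww)\big|\le\big(C\delta+o(1)\big)\|W\Pi'\|_2+o(1)\,\|W\Pi\|_2\,.
\end{equation}
The constant $C$ depends neither on $\delta$ nor on the size of the supports.
\end{lemma}

\begin{proof}
Let $(v,t)$ and $(v',t')$ run over orthonormal eigenpairs of $H$ and $H'$. The square of the left side of \eqref{lip} is $\sum(g(t)-g(t'))^2\langle v,v'\rangle^2$. Only pairs with $t\in I^+$ or $t'\in I^+$ contribute, and $(t-t')\langle v,v'\rangle=\langle v,Wv'\rangle$. This proves \eqref{lip}.

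Since $g(H)b=g(H)\hP b$, Lemma \ref{lem:flat} and \eqref{lip} give
\[
|g(H)b-g(H')\hP b|\le o(1)\big(\|W\Pi\|_2+\|W\Pi'\|_2\big)\,.
\]
For $t'\in I^+$ put $w_{t'}:=(H-t')^{-1}(1-\hP)b$. The inverse is taken on the range of $1-\hP$, where its norm is at most $2/\gamma$. As $b=(H-t')w+O(\delta)$, we have $w_{t'}=(1-\hP)w+O(\delta)$, and so $|w_{t'}-w|\le C\delta+o(1)$. Moreover,
\[
\langle v',(1-\hP)b\rangle=\langle(H-t')v',w_{t'}\rangle=\langle Wv',w_{t'}\rangle\,.
\]
Thus $|\langle v',(1-\hP)b-Ww\rangle|\le(C\delta+o(1))|Wv'|$. Summing the squares over $t'\in I^+$ bounds $|g(H')((1-\hP)b-Ww)|$ by $(C\delta+o(1))\|W\Pi'\|_2$, and \eqref{comp} follows.
\end{proof}

\subsection{Outliers correlate with the expectation matrix}

A matrix $S=S(G)$ with $\|S\|\le1$ is \emph{stable} if $\|S-S'\|=o(1)$, uniformly over graphs $G$ and edges $e$ of $G^\circ$ such that $B^\circ_R(e)$ has no tangled vertex. The case $S=1$ suffices for Theorem \ref{th:main}.

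\begin{proposition}\label{prop:key}
For every $\eps>0$ there are $\delta,K>0$ and finitely many rules $a_\alpha$ with the following property. For every stable $S$, uniformly over intervals $I$ with $I^{++}\subset[\lambda-\delta,\lambda+\delta]$,
\begin{equation}\label{key}
\E\|Sg_I(H)\|_2^2\le K\sum_\alpha\E\|Sg_I(H)a_\alpha P\|_2^2+\eps\,\E\cN(I^{++})+o(1)\,.
\end{equation}
\end{proposition}

\begin{proof}
We shall choose an integer $r$ large and then $\delta$ small. Constants $C$ depend on neither, constants $C_r$ may depend on $r$, and constants $C_*$ on both.

Choose a polynomial $h$ such that, on a fixed interval containing the spectrum of $H$ on every graph, $|h|\le C$ and $|h(t)-(t-\lambda)^{-1}|\le\delta$ for $|t-\lambda|\ge\gamma$. Put $u_x:=h(H)\one_x$ and $\ell:=r+R(\deg h+3)$. By Lemma \ref{lem:flat}, for untangled $x$,
\begin{equation}\label{green}
|(H-\lambda)u_x-\one_x|\le C\delta\,.
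\end{equation}
Write $\Gamma:=Sg_I(H)$, $\Pi:=1_{I^+}(H)$, $N:=\tr\Pi$ and $m(U):=\sum_{x\in U}\Pi_{xx}$. If $w$ is supported in $U$, then
\begin{equation}\label{mass}
|\Gamma w|\le|\Pi w|\le|w|\,m(U)^{1/2}\,,\qquad|\Gamma(H-\lambda)w|\le\delta\,|w|\,m(U)^{1/2}\,.
\end{equation}
For every function $F$ of the graph and $e=\{i,j\}$, independence gives
\begin{equation}\label{palm}
\E\big[A_{ij}F(G-e)\big]=\frac{p_{ij}}{1-p_{ij}}\,\E\big[(1-A_{ij})F(G)\big]\,.
\end{equation}

Call an error \emph{negligible} if its expected modulus is $o(1)(1+\E\cN(I^{++}))$. Below we sum bounded terms over vertices or edges of $G^\circ$. Whenever we apply \eqref{comp}, \eqref{green} or stability to a term, this is legitimate unless a tangled vertex lies at bounded distance in $G^\circ$. The expected number of such terms is $o(1)$. Their total error is thus negligible, and we omit it.

\medskip\noindent\emph{Step 1: short cycles.} Let $\mathcal C$ be the set of vertices within distance $10\ell$, in $G^\circ$, of a cycle of $G^\circ$ of length at most $10\ell$. We claim that $m(\mathcal C)$ is negligible.

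For $x\in\mathcal C$, choose an edge $e$ of such a cycle. Apply \eqref{comp} to the interval $I^+$ and to $(b,w)=(\one_x,u_x)$. If $\tilde m$ denotes the analogue of $m$ for $1_{I^{++}}(H)$, we get
\[
\Pi_{xx}\le|g_{I^+}(H)\one_x|^2\le C\,\tilde m'\big(B^\circ_{20\ell}(e)\big)+o(1)\,\tilde m\big(B^\circ_R(e)\big)\,.
\]
Each edge is chosen at most $C_*$ times, so the second terms have a negligible sum. To the first terms we apply \eqref{palm}. The endpoints of $e$ are within distance $10\ell$ in $G^\circ-e$, and each vertex is close to at most $C_*$ such pairs. The expected sum is therefore at most $C_*\pma\E\cN(I^{++})$, which proves the claim.

\medskip\noindent\emph{Step 2: from vertices to edges.} Call an oriented edge $e=(i,j)$ of $G^\circ$ \emph{regular} if $B^\circ_\ell(e)$ is a tree. Removing $e$ splits this tree into the side of $i$ and the side of $j$. Let $\chi_e$ be the projection onto the side of $j$, and $\Lambda_e$ the set of vertices on the side of $i$ at distance less than $r$ from $i$. For $x\in\Lambda_e$ set
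\[
b_{e,x}:=(H\chi_e-\chi_eH)u_x=(W\chi_e-\chi_eW)u_x\,.
\]
The two expressions agree because $H'$ does not connect the sides. In particular $b_{e,x}$ is supported in $B^\circ_R(e)$.

Suppose that $B^\circ_{2\ell}(x)$ is a tree. Let $0\le k<r$, and let $\chi$ be the projection onto $B^\circ_k(x)$. On the supports of $u_x$ and $Hu_x$ we have $\chi=1-\sum_e\chi_e$, where $e$ runs over the edges leaving $B^\circ_k(x)$. Hence
\[
\chi(H-\lambda)u_x=(H-\lambda)\chi u_x+\sum_eb_{e,x}\,.
\]
By \eqref{green} and \eqref{mass}, $|\Gamma\one_x-\sum_e\Gamma b_{e,x}|\le C\delta\,m(B^\circ_r(x))^{1/2}$. Take the scalar product with $\Gamma\one_x$, average over $k$, and sum over $x$. The vertices $x$ for which $B^\circ_{2\ell}(x)$ is not a tree contribute at most $C_*m(\mathcal C)$ to either side of the next identity. So, up to a negligible error,
\begin{equation}\label{flux}
\|\Gamma\|_2^2=\frac1r\sum_{e\text{ regular}}\ \sum_{x\in\Lambda_e}\langle\Gamma\one_x,\Gamma b_{e,x}\rangle+O(C_r\delta N)\,.
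\end{equation}
The crucial point is that, with a constant independent of $r$,
\[
\sum_{x\in\Lambda_e}|\Gamma b_{e,x}|^2\le\|\Pi(W\chi_e-\chi_eW)h(H)\|_2^2\le C\,m\big(B^\circ_R(e)\big)\,.
\]
We may therefore replace $\one_x$ by $\one_x-b_{e,x}$ in \eqref{flux}, at a cost $CN/r$.

\medskip\noindent\emph{Step 3: removing the edge.} Since $\chi_e\one_x=0$, \eqref{green} gives $(H-\lambda)\chi_eu_x=b_{e,x}+O(\delta)$. So Lemma \ref{lem:comp} applies to the pairs $(\one_x-b_{e,x},(1-\chi_e)u_x)$ and $(b_{e,x},\chi_eu_x)$. The corresponding vectors $b-Ww$ are
\[
v_{e,x}:=\one_x-(1-\chi_e)Wu_x\qquad\text{and}\qquad w_{e,x}:=-\chi_eWu_x\,.
\]
The first is supported on the side of $i$, and the second on the side of $j$. By \eqref{comp}, \eqref{mass} and stability, with $U_e:=B^\circ_{r+R}(e)$,
\[
\big|\langle\Gamma(\one_x-b_{e,x}),\Gamma b_{e,x}\rangle-\langle\Gamma'v_{e,x},\Gamma'w_{e,x}\rangle\big|\le\big(C\delta+o(1)\big)\big(m(U_e)+m'(U_e)\big)\,.
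\]
We have $\sum_em(U_e)\le C_rN$. By \eqref{palm} and the bound on the row sums of $P$, also $\E\sum_em'(U_e)\le C_r\E N$. Thus, up to a negligible error,
\begin{equation}\label{cavity}
\E\|\Gamma\|_2^2\le\E\sum_{e\text{ regular}}\frac1r\sum_{x\in\Lambda_e}\langle\Gamma'v_{e,x},\Gamma'w_{e,x}\rangle+\Big(\frac Cr+C_r\delta\Big)\E N\,.
\end{equation}
We now fix $r$ and $\delta$ so that $C/r+C_r\delta\le\eps/3$.

\medskip\noindent\emph{Step 4: averaging over the edge.} Consider the matrix $\frac1r\sum_{x\in\Lambda_e}v_{e,x}w_{e,x}^*$. Its entry $(y,z)$ vanishes unless $y$ is on the side of $i$ and $z$ on the side of $j$. It depends only on the classes of $(B^\circ_\ell(i),i,y)$ and $(B^\circ_\ell(j),j,z)$ in $G-e$. There are finitely many classes, so this matrix equals
\[
\sum_\alpha(a_\alpha'\one_i)(b_\alpha'\one_j)^*
\]
for a fixed finite family of rules $a_\alpha,b_\alpha$. We take their columns to vanish at vertices of degree at least $\Delta$.

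By \eqref{palm}, the first term on the right of \eqref{cavity} equals
\[
\E\sum_{i,j}\frac{p_{ij}}{1-p_{ij}}\,1_{\mathcal R_{ij}}\sum_\alpha\langle\Gamma a_\alpha\one_i,\Gamma b_\alpha\one_j\rangle\,,
\]
where $\mathcal R_{ij}$ is the event that $B^\circ_\ell(i)$ and $B^\circ_\ell(j)$ are trees and that $i,j$ are at distance more than $2\ell+1$ in $G^\circ$. We remove the denominator and the indicator. By \eqref{mass}, the denominator and the close pairs cost $C_*\pma N$. By Cauchy--Schwarz, the pairs for which one ball has a cycle cost $C_*(m(\mathcal C)N)^{1/2}$. Both errors are negligible. What remains inside the expectation is
\[
\sum_\alpha\tr\big(\Gamma a_\alpha Pb_\alpha^*\Gamma^*\big)\le C_*N^{1/2}\sum_\alpha\|\Gamma a_\alpha P\|_2\le K\sum_\alpha\|\Gamma a_\alpha P\|_2^2+\frac\eps3N\,.\qedhere
\]
\end{proof}

The last terms of \eqref{key} are absorbed by iteration. Suppose that $\E\cN(I)\le\beta+\frac12\E\cN(I^{++})$ whenever $I^{++}\subset[\lambda-\delta,\lambda+\delta]$. Applying this $\lceil2\log_2n\rceil$ times enlarges the interval by $o(1)$, and $\cN\le n$. Therefore
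\begin{equation}\label{iter}
\E\cN\big([\lambda-\delta/2,\lambda+\delta/2]\big)\le2\beta+1/n\,.
\end{equation}
In particular, \eqref{key} with $S=1$ shows that every $\lambda\notin\Sigma$ has a fixed neighbourhood $I_*$ such that
\begin{equation}\label{count}
\E\cN(I_*)\le C\tr P^2+o(1)\,.
\end{equation}

\subsection{The limiting operators: proof of Proposition \ref{prop:KS}}

We write $\tau_P(b)$ for the polynomial $\mu\mapsto\tau_\mu(b)$ evaluated at $P$.

\begin{lemma}\label{lem:lln}
For every rule $b$ and $\eps>0$, we have $\|Pb_GP-P^2\tau_P(b)\|\le\eps$ with probability $1-O(n^{-2})$.
\end{lemma}

\begin{proof}
Row $x$ of $b_G$ is found by revealing the neighbours of boundedly many vertices. Except with probability $O(\pma)$, this exploration can be coupled with the branching process in which the children of a vertex of type $i$ form a Poisson process of intensity $(p_{ij})_j$. The shape of this process is $\T$. Given the shape, the type of a vertex at depth $k$ has law $(P/d)^k(x,\cdot)$. So the rows of $\E b_G-\tau_P(b)$ have $\ell^1$-norm $O(\pma)$. The same holds for the columns, since $\tau_\mu(b^*)=\tau_\mu(b)$ by mass transport. Hence $\|\E b_G-\tau_P(b)\|=O(\pma)$.

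For the fluctuations we may assume that $b$ is Hermitian, by treating $b+b^*$ and $\mathrm i(b-b^*)$ separately. Flipping a pair $e$ changes $b_G$ by a matrix $Q_e$ of bounded norm. It is supported on a set $U_e$ of bounded size, at bounded distance from $e$ in $G$. The entries of $P^2$ are at most $d\pma$, so $(PQ_eP)^2\le C\pma P1_{U_e}P$. Resampling $e$ flips it with conditional probability at most $A_e+p_e$. For $Z=Pb_GP$, the matrix $\mathcal V$ of Theorem \ref{th:PMT} therefore has norm at most $C\pma(1+\max_xD_x)^C$. That theorem gives
\[
\E\|Z-\E Z\|^{2p}\le C_p\,n\,\pma^{\,p}(\log n)^{Cp}\,.
\]
Take $p=6$ and use Markov's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:KS}]
The first part follows an argument of Haagerup \cite{Haa}. Let $\mu^2\le d$, let $a$ be a rule and $q$ a polynomial, and put $b:=a^*q(H)^{2k}a$. Each row of $b_\T$ is a row of $b_T$ for some finite tree $T$, so its norm is at most $C\max_\Sigma|q|^{2k}$. It is supported within distance $Ck$. The expected size of generation $j$ is $d^j$, so Cauchy--Schwarz in \eqref{tau} gives
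\[
\langle[a],q(H_\mu)^{2k}[a]\rangle\le C\max_\Sigma|q|^{2k}\Big(\sum_{j\le Ck}(\mu^2/d)^j\Big)^{1/2}\le C\sqrt k\,\max_\Sigma|q|^{2k}\,.
\]
Letting $k\to\infty$, we find $|q|\le\max_\Sigma|q|$ on the support of the spectral measure of $[a]$. As $q$ is arbitrary and the vectors $[a]$ are dense, $\spec(H_\mu)\subset\Sigma$.

Now let $\mu^2>d$, which forces $d>1$. We use a pruned version of the matrix of \cite{Mas}. Call a vertex good if, for each $j\le k$, at most $k^3d^j$ vertices are at distance $j$ from it. Set $H(x,y):=1$ if $\dist(x,y)=k$ and the path from $x$ to $y$ consists of good vertices, and $H(x,y):=0$ otherwise. This is a rule of sufficiently large order.

Root a finite tree and split $H$ into $k+1$ parts, according to the distance $j$ from $x$ to the last common ancestor $z$ of $x$ and $y$. Each part is a direct sum, over good $z$, of $0$--$1$ blocks with at most $k^3d^j$ rows and $k^3d^{k-j}$ columns. So $\|H_T\|\le(k+1)k^3d^{k/2}$. On the other hand, in the tree $\T_k$ of Lemma \ref{lem:spine}, the sphere of radius $j$ around a vertex of the path has expected size at most $Cd^j$. By Markov's inequality the whole path is good with probability $1-O(1/k)$. Hence $\|H_\mu\|\ge|\tau_\mu(H)|\ge|\mu|^k/2$, which exceeds the previous bound for large $k$.
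\end{proof}

\subsection{Proofs of Theorems \ref{th:main} and \ref{th:sbm}}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\lambda\notin\mathcal S$. Apply Proposition \ref{prop:key} with $\eps=1/4$, and decrease $\delta$ so that $J:=[\lambda-\delta,\lambda+\delta]$ avoids $\mathcal S$. Given $\eps'>0$, choose a polynomial with $q\ge1$ on $J$ and $|q|\le\eps'$ on $\mathcal S$. For $\mu\in\mathcal M$ we have $0\le\tau_\mu(a_\alpha^*q(H)^2a_\alpha)\le C\eps'^2$. By continuity in $\mu$ and Lemma \ref{lem:lln}, with probability $1-O(n^{-2})$,
\[
\|1_J(H)a_\alpha P\|^2\le\|Pa_\alpha^*q(H)^2a_\alpha P\|\le C\eps'^2\,.
\]
On this event $\|g_I(H)a_\alpha P\|_2^2\le C\eps'^2\cN(I^+)$. For small $\eps'$, \eqref{key} with $S=1$ thus gives
\[
\E\cN(I)\le\tfrac12\E\cN(I^{++})+o(1)\,.
\]
By \eqref{iter}, w.h.p.\ a fixed neighbourhood of $\lambda$ contains no eigenvalue. By compactness, $\spec(H_G)$ lies w.h.p.\ in any given neighbourhood of $\mathcal S$.

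For the converse, let $\psi$ be a unit eigenvector of $P$ whose eigenvalue tends to $\mu\neq0$. Lemma \ref{lem:lln} gives $\langle\psi,b_G\psi\rangle\to\tau_\mu(b)$ in probability. Take first $\psi$ constant, and let $b$ be the diagonal rule indicating that the component of a vertex is a given finite tree. We find that w.h.p.\ this tree is a component of $G$. This accounts for $\Sigma$, which contains $\spec(H_0)$ by Proposition \ref{prop:KS}.

Finally, let $\mu\in\mathcal M\setminus\{0\}$ and $\lambda\in\spec(H_\mu)$. There is a rule $a$ with $|[a]|=1$ and $|(H_\mu-\lambda)[a]|<\eps$. Then w.h.p.\ $|(H_G-\lambda)a_G\psi|<\eps|a_G\psi|$, so $H_G$ has an eigenvalue within $\eps$ of $\lambda$.
\end{proof}

\begin{remark}\label{rem:unequal}
Suppose only that the row sums of $P$ are at most $d$, and that $\pma\le n^{-1/2-\kappa}$. Let $b_P$ act, by the formula defining $b_\mu$, on the $L^2$-space of the typed branching process in Lemma \ref{lem:lln}, with uniform root type. That lemma and its proof remain valid with $P^2\tau_P(b)$ replaced by $P\bar bP$, where $\bar b$ is the compression of $b_P$ to functions of the root type. Apply the first half of the preceding proof along subsequences on which $\spec(H_P)$ converges. It shows that w.h.p.\ $\spec(H_G)$ lies within $o(1)$ of $\Sigma\cup\spec(H_P)$.
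\end{remark}

\begin{proof}[Proof of Theorem \ref{th:sbm}]
By Lemma \ref{lem:lln} and polynomial approximation, for every continuous $f$,
\begin{equation}\label{weak}
\langle\ba_G,f(H_G)\bb_G\rangle\longrightarrow\langle[\ba],f(\overline H)[\bb]\rangle\quad\text{in probability}\,.
\end{equation}
So if the spectral subspace of $\overline H$ for an open interval has dimension at least $M$, then w.h.p.\ $H_G$ has at least $M$ eigenvalues in that interval. By \eqref{count}, $\E\cN(I_*)\le C_0$ for a neighbourhood $I_*$ of $\lambda$. Hence $\lambda$ is an isolated eigenvalue of finite multiplicity $M$, and $\rank\Pi\ge M$ w.h.p. For small $\eta$, Theorem \ref{th:main} shows that all eigenvalues counted by $\Pi$ tend to $\lambda$.

Given $\eps>0$, take $\delta,K,a_\alpha$ from Proposition \ref{prop:key}, with $\delta<\eta$ and $[\lambda-\delta,\lambda+\delta]\subset I_*$. Let $I:=[\lambda-\delta/2,\lambda+\delta/2]$, so that $g_I(H)=\Pi$ w.h.p. For $t>0$ put
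\[
Y_\alpha:=g_I(H)a_\alpha P\,,\qquad Y:=\sum_\alpha Y_\alpha Y_\alpha^*\,,\qquad S:=(1+tY)^{-1}\,.
\]
The matrix $S$ is stable. Indeed, $\|(a_\alpha-a'_\alpha)P\|=O(\pma^{1/2})$, while $\|g_I(H)-g_I(H')\|=o(1)$ by \eqref{lip} and Lemma \ref{lem:flat} applied to $G$ and $G-e$. Moreover $\|SY_\alpha\|_2^2\le\rank(P)/t$. For large $t$, \eqref{key} thus gives
\[
\E\|Sg_I(H)\|_2^2\le(C_0+1)\eps+o(1)\,.
\]
When $g_I(H)=\Pi$, the nonzero eigenvalues of $Y$ are those of the Gram matrix of the vectors $\mu_l\Pi a_\alpha\psi_l$. By \eqref{weak}, this Gram matrix tends to a matrix of rank at most $M$. If $\rank\Pi>M$, then $Y$ has an eigenvector in the range of $\Pi$ with eigenvalue $o(1)$, and so $\|S\Pi\|_2^2\ge1/2$. This has probability at most $2(C_0+1)\eps+o(1)$. As $\eps$ is arbitrary, $\rank\Pi=M$ w.h.p.

Finally, by \eqref{weak}, the vectors $\ba^i_G$ of the statement are w.h.p.\ within $O(\eps)$ of the range of $\Pi$, and their Gram matrix is $1+O(\eps)$. The last claim follows.
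\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:trim}]
By definition, $\lambda_*$ is the largest modulus in the support of the spectral measure of $A^\circ_\mu$ at $[1]$. By Lemma \ref{lem:pos}, it equals $\|A^\circ_\mu\|$. If $\lambda_*>2\sqrt{\Delta-1}$, Theorem \ref{th:sbm} shows that this measure has an atom at $\lambda_*$ or $-\lambda_*$. Both claims now follow from \eqref{weak} and Theorems \ref{th:main} and \ref{th:sbm}.
\end{proof}

\section{The semidefinite relaxation}\label{sec:sdp}

Here $G$ is the two-block model and $d>1$. We identify $\cH_d$ with the square integrable functions of $(\T,o)$, and write $J$ for the projection onto the constants. A local field is then an element of $\cH_0^m\oplus\cH_d^m$; we let $J$ act as zero on $\cH_0$. A \emph{potential} is a bounded measurable function $V$ of the rooted tree. It acts by multiplication on every $\cH_\mu$, and on $\ell^2(\T)$ through $V_x:=V(\T,x)$.

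\subsection{Duality}

\begin{lemma}\label{lem:dual}
Let $\eps\in(0,1)$, and choose $\Delta\ge1/\eps$ with $\E(D_o-D^\circ_o)\le\eps$. There is a potential $V\ge\eps$ such that $\E V\le s(d)+C\eps$, where $C$ depends only on $d$, and
\begin{equation}\label{feas}
V-A^\circ\ge\eps\ \text{ on }\cH_0\text{ and a.s.\ on }\ell^2(\T)\,,\qquad V-A^\circ+dJ\ge0\ \text{ on }\cH_d\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cE^\circ(u):=\langle u,(A^\circ-dJ)u\rangle$. This quadratic form has norm at most $\Delta+d$, and $|\cE^\circ(u)-\cE(u)|\le\eps$ if $|u_o|\le1$. For any local field $u$, let $\tilde u_x:=u_x1_{|u_x|^2\le1+\eps}$. Then
\[
\cE^\circ(\tilde u)\le(1+\eps)(s(d)+\eps)\,,\qquad\E|u_o-\tilde u_o|^2\le\frac2\eps\,\E(|u_o|^2-1)_+\,.
\]
Expanding the form around $\tilde u$, we get $\cE^\circ(u)\le s(d)+C\eps+K\,\E(|u_o|^2-1)_+$ for some $K=K(d,\Delta,\eps)$. In other words,
\[
\sup_u\ \min_{0\le V\le K}\Big(\cE^\circ(u)-\E\big[V(|u_o|^2-1)\big]\Big)\le s(d)+C\eps\,.
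\]
The pairs $(\cE^\circ(u),|u_o|^2)$ form a convex cone, since fields can be concatenated. The set $\{0\le V\le K\}$ is convex and weak-$*$ compact. By the minimax theorem \cite{Sion}, a single $V$ gives the bound for all $u$. Taking $u=0$ bounds $\E V$. Scaling $u$ gives $\cE^\circ(u)\le\E V|u_o|^2$.

Replacing $V$ by $V+\eps$ proves \eqref{feas} on $\cH_0$ and $\cH_d$. The spectral measure of $[1]\in\cH_0$ is the expected spectral measure of $\one_o\in\ell^2(\T)$. So the latter is a.s.\ supported in $[\eps,\infty)$, and by mass transport the same holds at every vertex.
\end{proof}

The potential $V$ need not be local. The next lemma transfers it to the finite graph nonetheless.

\begin{lemma}\label{lem:transfer}
Suppose that a potential $V$ satisfies \eqref{feas}, and that $V-A^\circ\ge0$ on $\cH_\mu$. Then $\limsup_n\E\SDP(G)\le\E V+\E(D_o-D^\circ_o)$.
\end{lemma}

\begin{proof}
We first construct uniformly bounded diagonal rules $V^k$, converging to $V$ in probability, such that $V^k-A^\circ\ge0$ on every finite tree. In this construction, neighbours are taken in the trimmed tree. For $x\sim y$, let $g_{xy}$ be the diagonal entry at $x$ of the inverse of $V-A^\circ$ with $y$ removed. Then $1/\|V\|_\infty\le g_{xy}\le1/\eps$, and Schur's complement formula gives
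\[
V_x=\frac1{g_{xy}}+\sum_{z\sim x,\,z\ne y}g_{zx}\,,\qquad V_x\ge\sum_{z\sim x}g_{zx}\,.
\]
Approximate $g$ and $V$ in probability by rules $g^k$ and $\tilde V^k$ with the same bounds. Let $V^k_x$ be the maximum of $\tilde V^k_x$ and of all the right-hand sides above, evaluated at $g^k$. Then $V^k\to V$ in probability. On a finite tree, root each trimmed component and sum the inequalities $2v_xv_y\le v_x^2/g^k_{xy}+g^k_{xy}v_y^2$ over all $x$ with parent $y$. This gives $V^k-A^\circ\ge0$.

We use the notation of Theorem \ref{th:sbm}, where $\psi_1$ is the constant vector and $\cH=\cH_d\oplus\cH_\mu$, or $\cH=\cH_d$ if $\mu=0$. Let $X$ be an optimizer for $\SDP(G)$. Pass to a subsequence that realizes the $\limsup$ and along which
\[
\frac1n\E\langle\ba_G,X\bb_G\rangle\longrightarrow\langle[\ba],\varrho[\bb]\rangle
\]
for all $\ba,\bb$. This is possible because the space of rules has countable dimension. Since $\tr X=n$, \eqref{weak} shows that the limits define an operator $\varrho\ge0$ with $\tr\varrho\le1$.

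Say that a uniformly bounded sequence of random matrices is \emph{modelled} by an operator $Y$ on $\cH$ if the following holds. For each $\eta>0$, there is a finite sum $\sum_i[\ba^i][\bb^i]^*$ within $\eta$ of $Y$ in norm, such that the matrices are w.h.p.\ within $\eta$ of $\sum_i\ba^i_G(\bb^i_G)^*$. If $(Y_n)$ is modelled by $Y$, then $\frac1n\E\tr(Y_nX)\to\tr(Y\varrho)$.

Let $H:=V^k-A^\circ$, and set $M_G:=H_G+d\psi_1\psi_1^*$ and $\overline M_k:=\overline H+dJ$, with $J$ acting on the first summand. The function $f(t):=\max(-t,0)$ vanishes on $\Sigma(H)$. So $f(H_G)$ is modelled by $f(\overline H)$, by Theorems \ref{th:main} and \ref{th:sbm}. For a polynomial $q$, expanding and using \eqref{weak} shows that $q(M_G)-q(H_G)$ is modelled by $q(\overline M_k)-q(\overline H)$. By uniform approximation the same holds for $f$. Hence $f(M_G)$ is modelled by $f(\overline M_k)$.

Since $X_{xx}=1$ and $|X_{xy}|\le1$,
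\[
\SDP(G)\le\frac1n\sum_x\big(V^k_x+D_x-D^\circ_x\big)+\frac1n\tr\big(f(M_G)X\big)\,.
\]
The expectation of the right side tends to $\E V^k+\E(D_o-D^\circ_o)+\tr(f(\overline M_k)\varrho)$. As $k\to\infty$, the uniformly bounded operators $\overline M_k$ converge strongly to a nonnegative operator. Thus $f(\overline M_k)\to0$ strongly, and the trace tends to $0$.
\end{proof}

\subsection{Near-optimal potentials are unbalanced}

It remains to obtain positivity on $\cH_\mu$ beyond the threshold. We shall show that the Green function of a near-optimal potential cannot decay at the rate $d^{-1/2}$ along every path.

\begin{definition}\label{def:test}
Fix integers $M,l\ge2$. A \emph{test path} in $\T$ is a path
\[
v_1,\ v_2,\ z,\ v_3,\ v_4,\ y_1,\dots,y_{l-1},\ v_5
\]
in which each $v_i$ has degree $3$, each $y_i$ has degree $2$, and $z$ has exactly $M$ further neighbours, all of them leaves. Its \emph{segments} are the four subpaths from $v_i$ to $v_{i+1}$. Given weights $t\ge0$ on the unoriented edges, let $t(x,y)$ be their product along the path from $x$ to $y$. A segment from $x$ to $y$ is \emph{balanced} if
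\[
d^{-1/4}\le d^{\dist(x,y)/2}\,t(x,y)\le d^{1/4}\,.
\]
\end{definition}

Let $V$ and $\Delta$ be as in Lemma \ref{lem:dual}. Choose a local field with $\cE(u)\ge s(d)-\eps$ and $|u_o|\le1$. Appending a diagonal rule to the $a_i$ does not change $\cE(u)$, so we may assume that $|u_o|=1$. Set $\mathbf h:=(0,\dots,0,d\,\E\phi(o))$, so that $|\mathbf h|\le d$, and define the residual $\mathbf r:=(V-A^\circ+dJ)u$. Explicitly,
\begin{equation}\label{res}
V_xu_x=\sum_yA^\circ_{xy}u_y-\mathbf h+\mathbf r_x\,.
\end{equation}
We have $0\le V-A^\circ+dJ\le V+D^\circ+d$. Cauchy--Schwarz for this nonnegative form, applied to $u$ and $\mathbf r/(V+D^\circ+d)$, gives
\[
\E\frac{|\mathbf r_o|^2}{V+D^\circ_o+d}\le\E V-\cE^\circ(u)\le C\eps\,.
\]
Hence $\E|\mathbf r_o|\le C\sqrt\eps$, with $C$ depending only on $d$.

Put $h_0:=\min\{1,(d^{1/4}+d^{-1/4}-2)/2\}$. Call $x$ \emph{bad} if $|\mathbf r_x|>h_0/2$ or $D_x>\Delta$. Erase every edge with an endpoint at distance at most $1$ from a bad vertex. Let $\tilde A$ and $\tilde D$ be the adjacency matrix and degrees of what remains. The root is bad with probability tending to $0$ as $\eps\to0$. By mass transport and Cauchy--Schwarz,
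\begin{equation}\label{cost}
\E(D_o-\tilde D_o)\to0\qquad\text{as }\eps\to0\,.
\end{equation}
Since $\tilde A$ is a principal submatrix of $A^\circ$ padded with zeros, $V-\tilde A\ge\eps$ on $\ell^2(\T)$. Let $\cG:=(V-\tilde A)^{-1}$. Its entries are nonnegative, and $1/V_x\le\cG_{xx}\le1/\eps$. If $y$ lies between $x$ and $z$, then $\cG_{xz}=\cG_{xy}\cG_{yz}/\cG_{yy}$. Therefore
\[
t(x,y):=\cG_{xy}/\sqrt{\cG_{xx}\cG_{yy}}
\]
is a product of edge weights, and $\sum_yt(x,y)^2\le\|V\|_\infty^2/\eps^2$.

\begin{lemma}\label{lem:unbal}
There are $M$ and $l$, depending only on $d$, such that every test path has an unbalanced segment.
\end{lemma}

\begin{proof}
Suppose that all four segments are balanced. Then no edge of the path was erased, so its vertices and their neighbours are not bad. In particular the edges from $z$ to its leaves were kept. By \eqref{res}, all these vertices satisfy
\begin{equation}\label{Vbound}
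V_x\le D_x+|\mathbf h|+h_0/2\,.
\end{equation}
Thus $\cG_{v_iv_i}\ge1/(d+4)$.

Consider a segment from $x$ to $y$. The inverse of the restriction of $\cG$ to $\{x,y\}$ is a Schur complement of $V-\tilde A$. Denoting its off-diagonal entry by $-c_{xy}$, we have
\begin{equation}\label{schur}
\frac{t(x,y)}{1-t(x,y)^2}=c_{xy}\sqrt{\cG_{xx}\cG_{yy}}\,.
\end{equation}
By balance, the left side lies between $C^{-1}d^{-\dist(x,y)/2}$ and $Cd^{-\dist(x,y)/2}$. Here and below $C$ depends only on $d$.

\emph{Case $|\mathbf h|<h_0$.} By \eqref{Vbound}, $V_{y_i}\le d^{1/4}+d^{-1/4}$. Now $1/c_{v_4v_5}$ is the determinant of the restriction of $V-\tilde A$ to $\{y_1,\dots,y_{l-1}\}$. By monotonicity it is at most $\sum_{j=0}^{l-1}d^{(l-1-2j)/4}\le ld^{l/4}$. So \eqref{schur} gives $d^{l/4}\le Cl$, which is false for large $l$.

\emph{Case $|\mathbf h|\ge h_0$.} We have $c_{v_1v_2}=c_{v_3v_4}=1$, so \eqref{schur} gives $\cG_{v_2v_2},\cG_{v_3v_3}\le C$. Next, $1/c_{v_2v_3}=\widehat V:=V_z-\sum_y1/V_y>0$, where $y$ runs over the leaves at $z$. So \eqref{schur} gives $\widehat V\le C$. Substituting \eqref{res} at the leaves into \eqref{res} at $z$, we find
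\[
\widehat Vu_z=-\sum_y\frac{\mathbf h-\mathbf r_y}{V_y}+u_{v_2}+u_{v_3}-\mathbf h+\mathbf r_z\,.
\]
Take the scalar product with $\mathbf h/|\mathbf h|$ and use $V_y\le d+2$. This yields $\widehat V\ge Mh_0/(2d+4)-d-3$, a contradiction for large $M$.
\end{proof}

\subsection{Proof of Theorem \ref{th:sdp}}

Let $u$ be a local field with $|u_o|\le1$. Form the Gram matrix of the vectors $u_x$ on $G$, replacing them by $0$ at the $o(n)$ vertices near short cycles, and raise its diagonal to $1$. This matrix is feasible. Since $G$ converges locally in probability to $\T$, with uniformly integrable degrees, its value tends to $\cE(u)$. Hence $\SDP(G)\ge s(d)-o(1)$ w.h.p. As $\SDP(G)\ge-d/n$, it is enough to prove that $\limsup_n\E\SDP(G)\le s(d)$.

Let $\rho<\sqrt d$ be given by Theorem \ref{th:growth} below, for the integers $M,l$ of Lemma \ref{lem:unbal}. It depends only on $d$, and not on $\eps$. Set $\mu_*(d):=d/\rho>\sqrt d$, and let $0<|\mu|<\mu_*(d)$.

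The matrix $K:=V^{-1/2}\tilde AV^{-1/2}$ has nonnegative entries. Its norm on $\ell^2(\T)$ is less than $1$, because $V-\tilde A\ge\eps$ and $\T$ is bipartite. Thus $\sum_jK^j=V^{1/2}\cG V^{1/2}$, and Theorem \ref{th:growth} gives
\[
\sum_{j\ge0}\tau_{|\mu|}(K^j)\le\frac{\|V\|_\infty}{\eps}\sum_{k\ge0}\Big(\frac{|\mu|}d\Big)^k\,\E\sum_{\dist(o,y)=k}t(o,y)<\infty\,.
\]
By Lemma \ref{lem:pos}, $\|K_\mu\|\le1$. Hence $V-\tilde A\ge0$ on $\cH_\mu$. This is also true for $\mu=0$.

Let $V^+:=V+D^\circ-\tilde D$. It satisfies \eqref{feas}, since $V^+\ge V$. Moreover, $(V^+-A^\circ)-(V-\tilde A)$ is the Laplacian of the edges erased from the trimmed tree, which is nonnegative on $\cH_\mu$ by mass transport. Lemma \ref{lem:transfer} therefore applies to $V^+$, and
\[
\limsup_n\E\SDP(G)\le s(d)+C\eps+\E(D_o-\tilde D_o)\,.
\]
We let $\eps\to0$ and use \eqref{cost}. \qed

\section{Weighted paths in a Galton--Watson tree}\label{sec:growth}

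If $\sum_yt(o,y)^2$ is bounded, Cauchy--Schwarz shows that
\[
Z_k:=\E\sum_{\dist(o,y)=k}t(o,y)
\]
is $O(d^{k/2})$. The next result gains an exponential factor, uniformly over weights that may depend on the whole tree. It is in the spirit of the dimension drop for harmonic measure found by Lyons, Pemantle and Peres \cite{LPP}.

\begin{theorem}\label{th:growth}
Let $d>1$ and $M,l\ge2$. There is $\rho\in(0,\sqrt d)$, depending only on $d,M,l$, with the following property. Let $t\ge0$ be edge weights that depend measurably and isomorphism-invariantly on the unrooted tree $\T$. Suppose that $\sum_yt(o,y)^2$ is a bounded random variable, and that a.s.\ every test path has an unbalanced segment. Then $\limsup_kZ_k^{1/k}\le\rho$.
\end{theorem}

\begin{proof}
The constants $c_i,C_i$ below depend only on $d,M,l$. Let $\alpha\in(d,d+1]$ satisfy $(\alpha/d)^{l/2}\le d^{1/8}$; we shall take it close to $d$.

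\medskip\noindent\emph{Two Markov chains.} For oriented edges, write $e\to f$ if $f$ follows $e$ without backtracking. Let $w_e$ be the sum, over all finite non-backtracking paths starting with $e$, of the product of $t^2$ along the path. Let $U_e$ be the same sum with $t^2$ replaced by $1/\alpha$. Then
\begin{equation}\label{rec}
w_e=t_e^2\Big(1+\sum_{e\to f}w_f\Big)\,,\qquad U_e=\frac1\alpha\Big(1+\sum_{e\to f}U_f\Big)\,.
\end{equation}
For $e\to f$, define the substochastic kernels
\[
p(e,f):=\frac{w_f}{1+\sum_{e\to f'}w_{f'}}\,,\qquad q(e,f):=\frac{U_f}{1+\sum_{e\to f'}U_{f'}}\,.
\]
By \eqref{rec}, every path $e_1\to\dots\to e_k$ satisfies
\begin{equation}\label{hell}
\prod_{i=1}^kt_{e_i}\le\alpha^{k/2}\sqrt{w_{e_1}U_{e_1}}\ \prod_{i=1}^{k-1}\sqrt{p(e_i,e_{i+1})\,q(e_i,e_{i+1})}\,.
\end{equation}
At an interior vertex $x$ of a path, let $p^+_x,q^+_x$ be the two transition probabilities along the path, and $p^-_x,q^-_x$ those along the reversed path.

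Let $e$ be the forward edge leaving $x$, and $\bar e$ its reversal. From the definition of $p$,
\[
\frac{w_e}{1+\sum_{\bar e\to f}w_f}=\frac{p^+_x(1-p^-_x)}{1-p^+_x}\,.
\]
The same holds for the backward edge with the signs exchanged. By \eqref{rec}, $t_e^4$ is the product of these ratios for $e$ and for $\bar e$. So for interior vertices $x$ before $y$,
\begin{equation}\label{rigid}
t(x,y)^4=\frac{p^+_x(1-p^-_x)}{1-p^+_x}\ \Big(\prod_zp^+_zp^-_z\Big)\ \frac{p^-_y(1-p^+_y)}{1-p^-_y}\,,
\end{equation}
where $z$ runs strictly between $x$ and $y$. With $q$ in place of $p$, the right side equals $\alpha^{-2\dist(x,y)}$.

\medskip\noindent\emph{Typical paths.} Let $M_j(e)$ be $d^{-j}$ times the number of vertices $j$ generations beyond the head of $e$. Then $\widehat U_e:=(\alpha-d)U_e=\sum_{j\ge0}(1-d/\alpha)(d/\alpha)^jM_j(e)$, so that
\[
\inf_jM_j(e)\le\widehat U_e\le\sup_jM_j(e)\,.
\]
Consider the path $x_0,\dots,x_k$ in the tree $\T_k$ of Lemma \ref{lem:spine}. Let $\xi_i:=1+\sum_e\sup_jM_j(e)$, the sum running over the edges that leave the path at $x_i$. The $\xi_i$ are i.i.d.\ and have an exponential moment, by Lemma \ref{lem:mart}. Iterating \eqref{rec}, the sum of $\widehat U_e$ over the edges of the path, in both orientations, is at most $2(d-1)^{-1}\sum_i\xi_i$.

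Cut $x_1,\dots,x_{k-1}$ into consecutive blocks of $l+5$ vertices. Call a block \emph{marked} if it is a test path and the side edge $e$ at each $v_i$ has $\inf_jM_j(e)\ge c_1$. By Lemma \ref{lem:mart}, for small $c_1$ the blocks are marked independently with positive probability. Call the path \emph{typical} if it has at least $2c_2k$ marked blocks and $\sum_i\xi_i\le C_1k$. For suitable constants and large $k$, Chernoff's bound shows that it is atypical with probability at most $e^{-c_3k}$. By Lemma \ref{lem:spine} and Cauchy--Schwarz, atypical paths contribute $O\big((de^{-c_3})^{k/2}\big)$ to $Z_k$.

\medskip\noindent\emph{Discrepancies.} Let $C_2:=2C_1/(c_2(d-1))$. In at least $c_2k$ marked blocks of a typical path, all oriented edges of the path that start in the block have $\widehat U_e\le C_2$. In such a block,
\[
q^\pm_{v_i}\le\frac{C_2}{C_2+c_1}<1\qquad(1\le i\le5)\,.
\]
The block has an unbalanced segment, from $x$ to $y$ say. By our choice of $\alpha$, we have $|t(x,y)^4-\alpha^{-2\dist(x,y)}|\ge c_4$. The right side of \eqref{rigid} is uniformly continuous as long as $p^+_x$ and $p^-_y$ stay away from $1$. Hence some vertex $z$ of the segment has $|p^+_z-q^+_z|\ge c_5$ or $|p^-_z-q^-_z|\ge c_5$. Call this a forward or a backward discrepancy.

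A typical path thus has at least $c_2k/2$ discrepancies of one kind. Reversing a path exchanges the two kinds and preserves its weight. By mass transport, typical paths therefore contribute to $Z_k$ at most twice as much as the paths with at least $c_2k/2$ forward discrepancies.

Let $\beta(e):=\sum_{e\to f}\sqrt{p(e,f)q(e,f)}$. We have
\[
\beta(e)\le1-\frac12\sum_{e\to f}\Big(\sqrt{p(e,f)}-\sqrt{q(e,f)}\Big)^2\,,
\]
so $\beta(e)\le1-c_5^2/8$ when $e$ leads to a forward discrepancy. The kernel $\sqrt{pq}/\beta$ is stochastic wherever $\beta>0$. Summing \eqref{hell}, these paths contribute at most
\[
\alpha^{k/2}\,(1-c_5^2/8)^{c_2k/2}\ \E\sum_{e\text{ leaving }o}\sqrt{w_eU_e}\,.
\]
The expectation is finite and does not depend on $k$. Since $c_2$ and $c_5$ do not depend on $\alpha$, we may choose $\alpha$ with $\alpha(1-c_5^2/8)^{c_2}<d$. This completes the proof.
\end{proof}

\appendix
\section{Auxiliary results}

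\begin{lemma}\label{lem:tangle}
The expected number of tangled vertices is $o(1)$.
\end{lemma}

\begin{proof}
If $x$ is tangled, at least two edges of its ball lie outside a breadth-first spanning tree. The tree paths from $x$ to their endpoints have at most $4L$ edges in total, and form one of $L^{O(1)}$ shapes. Each tree edge contributes a factor at most $d$ to the expected count, and each of the two other edges a factor at most $\pma$. The total is at most $nL^{O(1)}(d+1)^{4L}\pma^2\le L^{O(1)}n^{-\kappa}$.
\end{proof}

\begin{lemma}\label{lem:uni}
If $U$ is a finite connected graph with at most one cycle, then $\spec(H_U)\subset\Sigma$.
\end{lemma}

\begin{proof}
Suppose that $U$ has a cycle. Its universal cover is a $\mathbb Z$-periodic tree. Lift an eigenvector of $H_U$ and restrict it to $k$ consecutive periods. The result has norm of order $\sqrt k$, and satisfies the eigenvalue equation up to an error $O(1)$. The same is true on a large enough finite subtree. Let $k\to\infty$.
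\end{proof}

\begin{lemma}\label{lem:spine}
Let $\T_k$ consist of a path $x_0,\dots,x_k$ with an independent copy of $\T$ rooted at each $x_i$. For every isomorphism-invariant $F\ge0$,
\[
\E\sum_{\dist(o,y)=k}F(\T,o,y)=d^k\,\E F(\T_k,x_0,x_k)\,.
\]
\end{lemma}

\begin{proof}
Apply $k$ times the identity $\E[Df(D-1)]=d\,\E f(D)$ for a Poisson$(d)$ variable $D$.
\end{proof}

\begin{lemma}\label{lem:mart}
Let $d>1$, and let $M_j$ be $d^{-j}$ times the size of generation $j$ of $\T$. Then $\sup_jM_j$ has an exponential moment, and $\inf_jM_j>0$ with positive probability.
\end{lemma}

\begin{proof}
The functions $\varphi_j(s):=\E e^{sM_j}$ satisfy $\varphi_{j+1}(s)=\exp(d(\varphi_j(s/d)-1))$. With $C:=4d/(d-1)$, induction gives $\varphi_j(s)\le1+s+Cs^2$ for $0\le s\le1/C$. Doob's inequality yields the first claim. The martingale $M_j$ thus has a limit of mean $1$, and $\inf_jM_j>0$ whenever this limit is positive.
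\end{proof}

\begin{lemma}\label{lem:pos}
Let $K_\T$ be a symmetric matrix supported on the edges of $\T^\circ$, with bounded nonnegative entries that depend measurably and isomorphism-invariantly on $\T$. Define $K_\mu$ and $\tau_\mu(K^j)$ as for rules. For $\mu\ne0$,
\[
\|K_\mu\|\le\limsup_j\tau_{|\mu|}(K^{2j})^{1/2j}\,.
\]
\end{lemma}

\begin{proof}
Let $a$ be a rule of range $R$, and put $\theta:=|\mu|/d$. By the triangle inequality for $\dist$, followed by mass transport,
\[
\langle[a],K_\mu^{2j}[a]\rangle\le\theta^{-2R}\,\E\sum_{x,z,y}|a_\T(x,o)|\,K_\T^{2j}(x,z)\,|a_\T(z,y)|\,\theta^{\dist(x,z)}\le C_{a,\theta}\,\tau_{|\mu|}(K^{2j})\,.
\]
This bounds the support of the spectral measure of $[a]$, and these vectors are dense.
\end{proof}

We also used the matrix Efron--Stein inequality of Paulin, Mackey and Tropp \cite{PMT}.

\begin{theorem}\label{th:PMT}
Let $Z$ be a bounded Hermitian matrix that is a function of independent random variables $\omega=(\omega_e)$. Let $Z^{(e)}$ be obtained by resampling $\omega_e$, and set $\mathcal V:=\frac12\sum_e\E[(Z-Z^{(e)})^2\mid\omega]$. For every integer $p\ge1$,
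\[
\E\tr(Z-\E Z)^{2p}\le(4p-2)^p\,\E\tr\mathcal V^{\,p}\,.
\]
\end{theorem}

\end{document}
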